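\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,bm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf On the noise sensitivity of percolation\\ in arbitrary networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bm X(t)$ be a dynamical bit sequence whose coordinates open and close the bonds, sites, or hyperedges of an arbitrary finite network. Let $f$ be the indicator of the event that two given sets are connected. We determine when $f(\bm X(0))$ and $f(\bm X(t))$ are asymptotically independent. (i) If the biases of the bits stay away from $0$ and $1$, this happens if and only if the largest influence $\delta$ of a single bit tends to zero. Memory is then lost within a time of order $1/\log(1/\delta)$, and this order is optimal. Without any condition on the influences, all but an arbitrarily small part of the memory is carried by a bounded number of bits. (ii) For arbitrary biases, it happens if and only if there are no boosters of bounded size. Neither result assumes planarity, symmetry, criticality, or a bound on the degrees. We also give applications to crossings in all dimensions, and a hitting criterion in terms of Kolmogorov capacity.
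\end{abstract}

\section{Introduction and main results}

Let $\bm X=(X_1,\ldots,X_k)$ be a vector of independent bits, with $\P\{X_i=1\}=p_i\in(0,1)$. Give each bit its own Poisson clock of rate one, and redraw the bit whenever the clock rings. The resulting stationary process $\{\bm X(t)\}_{t\ge0}$ is the \emph{dynamical bit sequence} of Benjamini, H\"aggstr\"om, Peres, and Steif \cite{BHPS}. When the bits are the edges of a graph, it is the dynamical percolation of \cite{HPS}.

The memory of a function $f$ of the bits is measured by
\begin{equation}
 c_f(t):=\Cov\bigl(f(\bm X(0)),f(\bm X(t))\bigr).
\end{equation}
A sequence of Boolean functions $f_n$ is \emph{noise sensitive} if $c_{f_n}(t)\to0$ for every $t>0$. The number of bits and their biases may depend on $n$. Bit $i$ is \emph{pivotal} if flipping it changes the value of $f$, and the probability $I_i$ of this event is its \emph{influence}. Benjamini, Kalai, and Schramm \cite{BKS} proved that increasing functions of fair bits are noise sensitive if and only if
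\begin{equation}\label{eq:BKS}
 \sum_i I_i^2\to0.
\end{equation}

The weaker condition $\max_iI_i\to0$ does not suffice. The standard counterexample is majority: no single bit matters, but the sum of the bits diffuses and remembers its past for a time of order one. Khoshnevisan, Levin, and M\'endez-Hern\'andez \cite{KLM} studied the probability that this sum hits a given level during a time set $F$, and found two regimes. Near the extreme level $k$, times that are $1/k$ apart act as separate trials, and the answer is given by the Kolmogorov capacity of $F$. At the central level $k/2$ the diffusion is felt, and a different notion of size takes over.

Our goal is to show that no percolation event can store memory in the way that majority does. A \emph{network} is a finite set $V$ of points together with nonempty subsets $V_1,\ldots,V_k$, which we call \emph{links}. Link $i$ is \emph{open} when the $i$th bit is one, and an open link joins all of its points. The resulting connected components of $V$ are the \emph{clusters}. A \emph{connection function} is a function of the form
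\begin{equation}
 f:=\1\{\text{some cluster meets both $A$ and $B$}\},\qquad A,B\subseteq V.
\end{equation}
Bond percolation on a graph is the case $|V_i|=2$. For site percolation between disjoint sets, let $V$ consist of the sites and edges of the graph, and let $V_i$ consist of site $i$ and its incident edges.

Noise sensitivity of crossings was proved for critical planar lattices in \cite{BKS}, and was quantified in \cite{SS,GPS,TV}. It is known for a number of other models, among them planar continuum models \cite{ABGM,AGMT} and hierarchical lattices \cite{ABMT}; see also \cite{LP} for critical random graphs. Those proofs use information about the particular model, most often the decay of arm probabilities at criticality. Our first result needs no such information. For $J\subseteq\{1,\ldots,k\}$ write $f_J:=\E(f\mid X_j,\ j\in J)$.

\begin{theorem}\label{th:1}
For every $p\in(0,1/2]$ there are constants $c,C>0$ with the following property. Let $f$ be a connection function of bits whose biases lie in $[p,1-p]$. Let $0<\delta\le\e^{-3}$, and define $L:=\log(1/\delta)$ and $J:=\{i:I_i>\delta\}$. Then $|J|\le1/(p\delta^2)$, and for all $t>0$,
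\begin{equation}\label{eq:main}
 0\le c_f(t)-c_{f_J}(t)\le C\left(\e^{-ctL}+\frac{\log L}{\sqrt L}\right).
\end{equation}
In particular, a sequence of such functions is noise sensitive if and only if $\max_iI_i\to0$.
\end{theorem}

If all influences are at most $\delta$, then $f_J$ is constant, and \eqref{eq:main} shows that memory is lost as soon as $t\gg1/\log(1/\delta)$. We will see in \S\ref{sec:hit} that this time scale cannot be improved for general networks. It agrees with Talagrand's bound \cite{Tal} for the width of the threshold of an increasing event with small influences.

When the biases may tend to $0$ or $1$, influences no longer decide the matter \cite{BKS,LS}. For instance, join two points by $n$ disjoint paths of length two, and let $p_i=n^{-1/2}$. All influences tend to zero, but an open path survives for a time of order one. The cause is a bounded set of bits whose values change the conditional probability of the event. Such sets, often called \emph{boosters}, are the obstruction to a sharp threshold in the work of Friedgut and Bourgain \cite{Fr}. We measure their effect by
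\begin{equation}
 \beta_m(f):=\E\max_{|S|\le m}\bigl|f_S(\bm X)-\E f\bigr|.
\end{equation}
Our second result says that, for percolation, they are also the only obstruction to noise sensitivity.

\begin{theorem}\label{th:2}
A sequence of connection functions $f_n$, with arbitrary biases, is noise sensitive if and only if $\beta_m(f_n)\to0$ for every fixed $m\ge1$.
\end{theorem}

\begin{remark}
Majority shows that both theorems fail for general increasing functions. For events whose probability tends to zero, Keevash, Lifshitz, Long, and Minzer \cite{KLLM} proved that the absence of boosters implies a form of noise sensitivity. Theorem \ref{th:2} has content in the complementary case, where the probability stays away from $0$ and $1$. Sufficient conditions for functions with large symmetry groups and small bias appear in \cite{LM}. We do not claim that the last term in \eqref{eq:main} is optimal, and our proofs do not cover oriented networks. \qed
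\end{remark}

We prove Theorem \ref{th:1} in \S\ref{sec:1} and Theorem \ref{th:2} in \S\ref{sec:2}. Applications to crossings follow in \S\ref{sec:app}. In \S\ref{sec:hit} we return to the question of \cite{KLM}, and estimate the probability that a connection occurs at some time in a given set.

\section{Proof of Theorem \ref{th:1}}\label{sec:1}

Let $\sigma_i^2:=p_i(1-p_i)$ and $\chi_i:=(X_i-p_i)/\sigma_i$, and write $\sigma_S$ and $\chi_S$ for the corresponding products over $i\in S$. Every function $g$ of the bits has an orthonormal expansion $g=\sum_S\hat g(S)\chi_S$, and
\begin{equation}\label{eq:cov}
 c_g(t)=\sum_{S\ne\varnothing}\e^{-t|S|}\hat g(S)^2.
\end{equation}
Let $\nabla_ig$ be the value of $g$ with bit $i$ set to one, minus its value with bit $i$ set to zero, and let $\nabla_S:=\prod_{i\in S}\nabla_i$. With $\|\cdot\|$ denoting the $L^2(\P)$ norm,
\begin{equation}\label{eq:grad}
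 \sigma_S\nabla_Sg=\sum_{T\supseteq S}\hat g(T)\chi_{T\setminus S},
 \qquad
 \sigma_S^2\|\nabla_Sg\|^2=\sum_{T\supseteq S}\hat g(T)^2.
\end{equation}
If $f$ is increasing and Boolean, then $\nabla_if$ is the indicator that $i$ is pivotal. Hence $\hat f(\{i\})=\sigma_iI_i$, and
\begin{equation}\label{eq:Bessel}
 \sum_i\sigma_i^2I_i^2\le\Var f\le\tfrac14.
\end{equation}

We will often use the fact that fixing some bits of a connection function leaves a connection function of the other bits. Indeed, one deletes each closed link and identifies the points of each open one. Until further notice, $C$ denotes a universal constant that may change from line to line.

Both theorems rest on the following estimate. It says that small influences contribute little to \eqref{eq:Bessel}, however many of them there are.

\begin{proposition}\label{pr:key}
For every connection function, all biases, and all $\eta\in(0,1)$,
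\begin{equation}
 \sum_{i:\,I_i\le\eta}\sigma_i^2I_i^2\le\frac{C}{\sqrt{\log(1/\eta)}}.
\end{equation}
\end{proposition}

Here is an outline of the proof. A pivotal link lies between two different large clusters. Such links are rare (Lemma \ref{lem:rare}), and they tend to keep this property when a few other links are closed (Lemma \ref{lem:robust}). A slightly thinned configuration therefore confines the pivotal links to a small set. If the proposition failed, then undoing the thinning would produce a definite amount of variance at each of many scales. But the total variance is at most $1/4$.

Lemma \ref{lem:rare} adapts the fluctuation argument of Aizenman, Kesten, and Newman \cite{AKN,GGR}, in the ghost-field form due to Hutchcroft \cite{Hut}. The idea of playing two-time pivotal probabilities against the total variance was used in the plane by Tassion and Vanneuville \cite{TV}.

\subsection*{Three lemmas on clusters}

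Fix a network, two distinct points $a$ and $b$ called \emph{terminals}, and numbers that satisfy
\begin{equation}\label{eq:w}
 0\le w_i\le\eta,\qquad\sum_iw_i^2\le1,\qquad1\le\lambda\le1/\eta.
\end{equation}
In this subsection the states $Z_i$ of the links are independent, and $\pi_i:=\P\{Z_i=1\}$ lies in $[1/4,1/2]$. Independently of everything else, \emph{mark} link $i$ with probability $\lambda^2w_i^2$. A \emph{seed} is a link that is open and marked. A cluster is \emph{green} if it contains a terminal or a seed. Whenever we change the state of a link, all marks are kept fixed. For a set $Q$ of links define
\begin{equation}
 h(Q):=\sum_{i\in Q}w_i(Z_i-\pi_i),\qquad v(Q):=\sum_{i\in Q}w_i^2.
\end{equation}

An \emph{exploration} examines links one at a time, learning the state and the mark of each. The next link, and the decision to stop, depend only on what has been learned. If $Q$ is the set of examined links, then $h(Q)$ is the final value of a martingale. Therefore
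\begin{equation}\label{eq:mart}
 \E h(Q)=0,\qquad\E[h(Q)^2]\le\tfrac14\E v(Q).
\end{equation}
This remains true if all marks are known in advance, and also if $Q$ is replaced by the set of links examined after a stopping time. When the marks are not known in advance, link $i$ is found to be a seed with conditional probability at least $\lambda^2w_i^2/4$. In that case,
\begin{equation}\label{eq:Wald}
 \E v(Q)\le4\lambda^{-2}\,\E[\text{number of seeds in }Q].
\end{equation}

Let $[D]$ denote the set of links that meet a set $D$ of points. Let $G$ be the union of $[D]$ over all green clusters $D$, and let $G^*$ be the union of $G$ and the set of marked links. Given the marks, $G^*$ is the set examined by an exploration: first examine the marked links, and then grow the clusters of the terminals and the seeds. We call this the \emph{green exploration}.

Let $N_i$ be the number of green clusters that meet $V_i$ when link $i$ is set to be closed. It does not depend on the state or the mark of link $i$. We call $i$ a \emph{junction} if $N_i\ge2$.

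\begin{lemma}\label{lem:rare}
We have $\sum_iw_i\,\E(N_i-1)_+\le C\lambda$.
\end{lemma}

\begin{proof}
An open link meets only one cluster, while a closed link $i$ meets $N_i$ green clusters. Hence
\begin{equation}\label{eq:AKN}
 \sum_{i\text{ closed}}w_i\pi_i(N_i-1)_+=h(G)-\sum_{D\text{ green}}h([D]).
\end{equation}
The expectation of the left side is at least $\frac3{16}\sum_iw_i\E(N_i-1)_+$.

By \eqref{eq:mart}, $\E h(G^*)=0$. All links of $G^*\setminus G$ are marked, so
\begin{equation}
 \E h(G)\le\sum_iw_i\cdot\lambda^2w_i^2\le\lambda^2\eta\le\lambda.
\end{equation}
If $D$ is the cluster of a given terminal, then $\E|h([D])|\le1/2$, again by \eqref{eq:mart}.

It remains to treat the clusters that contain seeds. If $i$ is a seed, let $D_i$ be its cluster and $\nu_i$ the number of seeds in $D_i$. Then
\begin{equation}\label{eq:seeds}
 \sum_{D\text{ contains a seed}}|h([D])|=\sum_{i\text{ a seed}}\frac{|h([D_i])|}{\nu_i}.
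\end{equation}
Condition on $i$ being a seed, and fix $n\ge1$. Explore the rest of $[D_i]$, but stop if $n$ further seeds are found. On the event $\{\nu_i\le n\}$ all of $[D_i]\setminus\{i\}$ is examined. Therefore \eqref{eq:mart} and \eqref{eq:Wald} give
\begin{equation}
 \E\bigl(|h([D_i])|\,\1\{\nu_i\le n\}\bigm|i\text{ is a seed}\bigr)
 \le w_i+\frac{\sqrt n}\lambda\le\frac{2\sqrt n}\lambda.
\end{equation}
Since $1/\nu=\sum_{n\ge\nu}1/(n(n+1))$, the expectation of \eqref{eq:seeds} is at most
\begin{equation}
 \sum_i\lambda^2w_i^2\sum_{n\ge1}\frac{2\sqrt n}{\lambda\,n(n+1)}\le C\lambda.
\end{equation}
Insert these three estimates in \eqref{eq:AKN}, and recall that $\lambda\ge1$.
\end{proof}

The next lemma is a second-moment bound for pivotal links. It holds, with the same proof, when one or both terminals are absent from the network.

\begin{lemma}\label{lem:piv}
Let $W\subseteq V$, and let $H$ be the event that some green cluster meets $W$. Let $R$ be the sum of $w_j$ over all open links $j$ that are pivotal for $H$. Then $\E(R^2)\le C\lambda^{-2}\P(H)$.
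\end{lemma}

\begin{proof}
If $W$ contains a terminal, then $R=0$. Otherwise, explore the clusters of the points of $W$. Stop on finding an open link that is marked or contains a terminal; in that case $H$ occurs. If the clusters are exhausted first, then $H$ fails. Let $Q$ be the set of examined links. Every pivotal link belongs to $Q$. Moreover, $Q$ contains at most one seed, and none unless $H$ occurs. By \eqref{eq:Wald}, $\E v(Q)\le4\lambda^{-2}\P(H)$. Thus it suffices to prove that
\begin{equation}\label{eq:goal}
 \E(R^2)\le C\,\E v(Q).
\end{equation}

We begin with the sum $R'$ of $w_j$ over the \emph{closed} pivotal links. It vanishes on $H$. Suppose that $H$ fails. A closed pivotal link is marked or meets a green cluster, so it lies in $Q\cap G^*$. Also, every link of $Q\cap G^*$ is closed, because an open one would lie in a green cluster that meets $W$. Consequently,
\begin{equation}
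 \tfrac14R'\le-h(Q\cap G^*)=h(Q\setminus G^*)-h(Q)\qquad\text{on }H^c.
\end{equation}
Let $Q':=Q\setminus G^*$ on $H^c$, and $Q':=\varnothing$ on $H$. Given the marks, run the green exploration, which determines whether $H$ occurs. If $H$ fails, go on to explore the clusters of the points of $W$. The links examined in this second phase are exactly those of $Q'$. Thus the second bound in \eqref{eq:mart} applies to $Q'$ as well as to $Q$. Since $Q'\subseteq Q$,
\begin{equation}\label{eq:closed}
 \E(R'^2)\le32\,\E[h(Q')^2]+32\,\E[h(Q)^2]\le16\,\E v(Q).
\end{equation}

Next we compare $R$ with $R'$. Fix $j\ne l$, the marks, and all states other than $Z_j$ and $Z_l$. Then $\1_H$ is an increasing function of two bits. Say that $j$ and $l$ are \emph{in series} if this function is $\min(Z_j,Z_l)$, and \emph{in parallel} if it is $\max(Z_j,Z_l)$. The value of $\nabla_j\nabla_l\1_H$ is $1$ in the first case, $-1$ in the second, and $0$ otherwise. Let $\varphi(u)$ be the probability of $H$ when every $\pi_j$ is replaced by $\pi_j+uw_j$. Then
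\begin{equation}
 \varphi''(0)=\sum_{j\ne l}w_jw_l\bigl(\P\{j,l\text{ in series}\}-\P\{j,l\text{ in parallel}\}\bigr).
\end{equation}
Two open pivotal links are in series. Two links in parallel are both closed, and hence both pivotal, with conditional probability at least $1/4$. The diagonal terms of $R^2$ sum to at most $v(Q)$. It follows that
\begin{equation}\label{eq:open}
 \E(R^2)\le\E v(Q)+\varphi''(0)+4\E(R'^2).
\end{equation}

Finally, let $\xi_j:=w_j(Z_j-\pi_j)/(\pi_j(1-\pi_j))$. The first exploration determines $H$, so a change of measure gives $\varphi(u)=\E[\1_H\prod_{j\in Q}(1+u\xi_j)]$. By the orthogonality of martingale increments,
\begin{equation}
 \varphi''(0)\le\E\Bigl[\Bigl(\sum_{j\in Q}\xi_j\Bigr)^2\Bigr]\le\tfrac{16}3\E v(Q).
\end{equation}
This, \eqref{eq:closed}, and \eqref{eq:open} prove \eqref{eq:goal}.
\end{proof}

If $i$ is a junction, let $R_i$ be the sum of $w_j$ over the open links $j\ne i$ such that $i$ ceases to be a junction when $j$ is closed. Otherwise let $R_i:=0$.

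\begin{lemma}\label{lem:robust}
We have $\sum_iw_i\,\E(R_i^2)\le C/\lambda$.
\end{lemma}

\begin{proof}
Fix $i$, and remove link $i$ from the network. For a set $D$ of points, form a reduced network by deleting $D$ and the links of $[D]$. Let $H^D$ and $R^D$ be the event and the variable of Lemma \ref{lem:piv} in the reduced network, with $W:=V_i\setminus D$. They are independent of the event that $D$ is a green cluster, since that event depends only on the links of $[D]$. If $D$ is a green cluster, then $H^D$ says that some other green cluster meets $V_i$.

Closing a link changes only the cluster that contains it. Therefore $R_i>0$ implies $N_i=2$. Moreover, if $j$ contributes to $R_i$, then one of the two green clusters that meet $V_i$, say $D$, does not contain $j$. It follows that $j$ contributes to $R^D$. Thus $R_i^2\le2\sum_D(R^D)^2$, where the sum is over the green clusters that meet $V_i$. By Lemma \ref{lem:piv},
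\begin{equation}\begin{split}
 \E(R_i^2)&\le C\lambda^{-2}\sum_{D:\,D\cap V_i\ne\varnothing}\P\{D\text{ is a green cluster}\}\,\P(H^D)\\
 &=C\lambda^{-2}\,\E\bigl(N_i\1\{N_i\ge2\}\bigr)\le2C\lambda^{-2}\,\E(N_i-1)_+.
\end{split}\end{equation}
Multiply by $w_i$, sum over $i$, and apply Lemma \ref{lem:rare}.
\end{proof}

\subsection*{Proof of Proposition \ref{pr:key}}

Write $\ell:=\log(1/\eta)$. We first prove that, for a connection function of \emph{fair} bits and all weights $w_i$ as in \eqref{eq:w},
\begin{equation}\label{eq:fair}
 \sum_iw_iI_i\le C\ell^{-1/4}.
\end{equation}
We then deduce the proposition from this.

\begin{proof}[Proof of \eqref{eq:fair}]
By \eqref{eq:Bessel} the left side is at most one, so we may assume that $\eta\le1/16$. We may also assume that $f$ is not constant. After identifying the points of $A$, and those of $B$, we have $A=\{a\}$ and $B=\{b\}$ with $a\ne b$.

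Let $U_1,\ldots,U_k$ be independent and uniform on $[0,1]$, and define
\begin{equation}
 Z_i^s:=\1\{U_i\le\tfrac12-sw_i\}\qquad\text{for }0\le s\le s_*:=\eta^{-1/2}.
\end{equation}
Then $Z^0$ consists of fair bits, and links close as $s$ increases. Since $s_*\eta\le1/4$, the three lemmas apply to every $Z^s$. Let $\Pi_i$ be the event that $i$ is pivotal for $f$ in $Z^0$, and set
\begin{equation}
 b_i(s):=\P(\Pi_i\mid Z^s),\qquad\mathcal D(s):=\sum_iw_i\,\E[b_i(s)^2].
\end{equation}

The variables $\E(2Z_i^0-1\mid Z_i^s)$ are independent and centered, and have variances $\rho_i(s):=(1-2sw_i)/(1+2sw_i)$. By \eqref{eq:grad},
\begin{equation}
 \E[b_i(s)^2]=4\sum_{S\ni i}\hat f(S)^2\prod_{j\in S\setminus\{i\}}\rho_j(s).
\end{equation}
Because $-\rho_i'(s)\ge w_i$, we see that $\mathcal D(s)$ is at most $-4$ times the derivative of $\sum_{S\ne\varnothing}\hat f(S)^2\prod_{j\in S}\rho_j(s)$. Consequently,
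\begin{equation}\label{eq:budget}
 \int_0^{s_*}\mathcal D(u)\,\d u\le4\Var f\le1.
\end{equation}
Since $\int_1^{s_*}\d u/u=\ell/2$, we can choose $s\in[1,s_*]$ such that
\begin{equation}\label{eq:s}
 s\,\mathcal D(s)\le2/\ell.
\end{equation}
Set $\lambda:=s\sqrt\ell$. Then $\lambda\ge1$ and $\lambda\eta\le\sqrt{\eta\ell}\le1$. Mark the links with this value of $\lambda$, independently of the $U_i$. Let $\mathcal J_i(u)$ be the event that $i$ is a junction in $Z^u$, and let $R_i(u)$ be the value of $R_i$ in $Z^u$.

On $\Pi_i$, when link $i$ is closed, the clusters of $a$ and $b$ in $Z^0$ are distinct and both meet $V_i$. Thus $\Pi_i\subseteq\mathcal J_i(0)$. If $\Pi_i$ occurs and $\mathcal J_i(s)$ does not, then $i$ ceases to be a junction at the closing time of some link $j\ne i$. On $[0,s]$ the closing time of $j$ has density $w_j$. Hence
\begin{equation}
 \P\bigl(\Pi_i\setminus\mathcal J_i(s)\bigr)\le\int_0^s\sum_{j\ne i}w_j\,\P(A_{ij}(u))\,\d u.
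\end{equation}
Here $A_{ij}(u)$ is the event that: (i) $\Pi_i$ occurs when $j$ is set to be open in $Z^0$; and (ii) in $Z^u$, link $i$ is a junction when $j$ is set to be open, but not when $j$ is set to be closed. This event does not depend on $U_j$. Therefore $\P(A_{ij}(u))\le4\P(A_{ij}(u)\cap\{Z_j^u=1\})$. On the last event $\Pi_i$ occurs and $j$ contributes to $R_i(u)$. Conditioning on $Z^u$ and the marks, we obtain
\begin{equation}
 \P\bigl(\Pi_i\setminus\mathcal J_i(s)\bigr)
 \le4\int_0^s\E[\1_{\Pi_i}R_i(u)]\,\d u=4\int_0^s\E[b_i(u)R_i(u)]\,\d u.
\end{equation}
In the same way, $\P(\Pi_i\cap\mathcal J_i(s))=\E[b_i(s)\1_{\mathcal J_i(s)}]$. Add these two relations, multiply by $w_i$, and sum. The Cauchy--Schwarz inequality and Lemmas \ref{lem:rare} and \ref{lem:robust} give
\begin{equation}\begin{split}
 \sum_iw_iI_i&\le C\sqrt{\lambda\,\mathcal D(s)}+\frac C{\sqrt\lambda}\int_0^s\sqrt{\mathcal D(u)}\,\d u\\
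 &\le C\sqrt{\lambda\,\mathcal D(s)}+C\sqrt{s/\lambda}.
\end{split}\end{equation}
The second line uses \eqref{eq:budget}. By \eqref{eq:s} and the choice of $\lambda$, both terms are at most $C\ell^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:key}]
Let $\Sigma$ denote the sum to be estimated. If $\Sigma\le\eta$ we are done, since $\eta\le\ell^{-1/2}$. Otherwise define $w_i:=\Sigma^{-1/2}I_i\1\{I_i\le\eta\}$. Then
\begin{equation}
 w_i\le\sqrt\eta,\qquad\sum_i\sigma_i^2w_i^2=1,\qquad\sum_i\sigma_i^2w_iI_i=\sqrt\Sigma.
\end{equation}

We pass to fair bits by sampling in two stages, as in \cite{ABGM}. Let $r_i:=\min(p_i,1-p_i)$, so that $\sigma_i^2\le r_i\le2\sigma_i^2$. Put each $i$ in a random set $T$, independently, with probability $2r_i$. If $i\in T$, let $X_i$ be a fair bit. If not, give $X_i$ its more likely value. This produces the correct law for $\bm X$.

Given $T$, the function $f$ is a connection function of the fair bits in $T$. Denote its influences by $I_i^T$. Whether $i$ is pivotal depends only on the other bits, so $\E(I_i^T\mid i\in T)=I_i$. Apply \eqref{eq:fair}, with $\sqrt\eta$ in place of $\eta$, to the weights $w_i/(1+\sqrt{v(T)})$, where $v(T)=\sum_{i\in T}w_i^2$. We find that
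\begin{equation}
 \sqrt\Sigma\le\sum_i2r_iw_iI_i=\E\sum_{i\in T}w_iI_i^T\le C\ell^{-1/4}\,\E\bigl(1+\sqrt{v(T)}\bigr).
\end{equation}
Since $\E v(T)\le4$, the proposition follows.
\end{proof}

\subsection*{Proof of Theorem \ref{th:1}}

We need a fourth-moment inequality. It is a version of the global hypercontractivity of \cite{KLLM}. We include their replacement argument because our biases are unequal. A function $g$ has \emph{degree} at most $m$ if $\hat g(S)=0$ whenever $|S|>m$.

\begin{lemma}\label{lem:four}
If $g$ has degree at most $m$, then
\begin{equation}\label{eq:four}
 \E(g^4)\le144^m\sum_S\sigma_S^2\|\nabla_Sg\|^4.
\end{equation}
If, in addition, all biases lie in $[p,1-p]$, then $\E(g^4)\le M^m\|g\|^4$, where $M:=288/(p(1-p))$.
\end{lemma}

\begin{proof}
Let $\varepsilon_1,\ldots,\varepsilon_k$ be independent fair signs. We have $|\E\chi_i^3|\le\sigma_i^{-1}$ and $\E\chi_i^4\le\sigma_i^{-2}$. For real $x$ and $y$, the bound $4|xy^3|/\sigma_i\le2x^2y^2+2y^4/\sigma_i^2$ then gives
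\begin{equation}
 \E(x+y\chi_i)^4\le x^4+8x^2y^2+3\sigma_i^{-2}y^4\le\E(x+2y\varepsilon_i)^4+3\sigma_i^{-2}y^4.
\end{equation}
Apply this to each coordinate in turn, to obtain
\begin{equation}
 \E(g^4)\le\sum_S3^{|S|}\sigma_S^{-2}\,
 \E\Bigl[\Bigl(\sum_{T\supseteq S}\hat g(T)\prod_{i\in T\setminus S}2\varepsilon_i\Bigr)^4\Bigr].
\end{equation}
Bonami's lemma \cite[\S9.1]{OD} states that $\E(q^4)\le9^n(\E q^2)^2$ for every polynomial $q$ of degree at most $n$ in fair signs. So the last expectation is at most $144^{m-|S|}(\sum_{T\supseteq S}\hat g(T)^2)^2$, and \eqref{eq:four} follows from \eqref{eq:grad}. For the second claim, \eqref{eq:grad} shows that $\|\nabla_Sg\|^2\le(p(1-p))^{-m}\|g\|^2$ and $\sum_S\sigma_S^2\|\nabla_Sg\|^2\le2^m\|g\|^2$.
\end{proof}

We record two elementary facts. First, if $b=x+y$ and $\eta>0$, then
\begin{equation}\label{eq:split}
 b^2\1\{b>\eta\}\le16\eta^{-2}x^4+4y^2,
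\end{equation}
because one of $|x|$ and $|y|$ is at least $b/2$. Second, let $\Gamma$ be a random set, independent of $\bm X$, that contains each $j$ independently with probability $\gamma_j$. Then
\begin{equation}\label{eq:restrict}
 \E(g_\Gamma^2)=\sum_S\hat g(S)^2\prod_{j\in S}\gamma_j.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:1}]
Constants may now depend on $p$. The bound on $|J|$ follows from \eqref{eq:Bessel}. By \eqref{eq:cov},
\begin{equation}\label{eq:Delta}
 \Delta(t):=c_f(t)-c_{f_J}(t)=\sum_{S\not\subseteq J}\e^{-t|S|}\hat f(S)^2.
\end{equation}
This is nonincreasing in $t$ and lies in $[0,1/4]$. Hence it suffices to prove \eqref{eq:main} for $1/L\le t\le1$.

Let $\tau:=1-\e^{-t/2}$, so that $\tau\ge t/3$. For $u\in[0,1]$, let $\Gamma'$ consist of $J$ together with each $i\notin J$, independently, with probability $u$. Obtain $\Gamma$ from $\Gamma'$ by deleting each element independently with probability $\tau$. Define $b_i:=(\nabla_if)_\Gamma$ and $b_i':=(\nabla_if)_{\Gamma'}$. Their laws depend on $u$.

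By \eqref{eq:grad} and \eqref{eq:restrict}, the derivative in $u$ of $\sum_S(1-\tau)^{|S|}u^{|S\setminus J|}\hat f(S)^2$ is $(1-\tau)\sum_{i\notin J}\sigma_i^2\E(b_i^2)$. Since $(1-\tau)^2=\e^{-t}$,
\begin{equation}\label{eq:int}
 \Delta(t)\le\int_0^{1-\tau}\sum_{i\notin J}\sigma_i^2\,\E(b_i^2)\,\d u.
\end{equation}
The same computation without the deletions gives
\begin{equation}\label{eq:int'}
 \int_0^1\sum_{i\notin J}\sigma_i^2\,\E(b_i'^2)\,\d u\le\Var f\le\tfrac14.
\end{equation}
We split \eqref{eq:int} according to whether $b_i$ exceeds $\eta:=\delta^{1/4}$.

Given $\Gamma$ and the bits in $\Gamma$, the numbers $b_i$ with $i\notin\Gamma$ are the influences of a connection function. Also, $b_i$ is independent of the event $\{i\notin\Gamma\}$, which has probability at least $1-u$ when $i\notin J$. Proposition \ref{pr:key} therefore yields
\begin{equation}\label{eq:small}
 \sum_{i\notin J}\sigma_i^2\,\E\bigl(b_i^2\1\{b_i\le\eta\}\bigr)\le\frac C{(1-u)\sqrt L}.
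\end{equation}
These terms contribute at most $C\log(1/\tau)/\sqrt L\le C\log L/\sqrt L$ to \eqref{eq:int}.

For the other terms, fix $i\notin J$ and condition on $\Gamma'$. Then $g:=b_i'$ is a function of the bits, $b_i=g_\Gamma$, and $\|g\|^2\le I_i\le\delta$. Let $m:=\lfloor L/(4\log M)\rfloor$. Split $g$ into its parts of degree at most $m$ and greater than $m$, and let $b_i=x+y$ be the corresponding decomposition. Jensen's inequality and Lemma \ref{lem:four} bound $x$, and \eqref{eq:restrict} bounds $y$:
\begin{equation}
 \E(x^4\mid\Gamma')\le M^m\|g\|^4\le\delta^{3/4}\|g\|^2,\qquad
 \E(y^2\mid\Gamma')\le(1-\tau)^{m+1}\|g\|^2.
\end{equation}
It follows from \eqref{eq:split} that
\begin{equation}
 \E\bigl(b_i^2\1\{b_i>\eta\}\bigr)\le\bigl(16\delta^{1/4}+4\e^{-ctL}\bigr)\E(b_i'^2).
\end{equation}
By \eqref{eq:int'}, these terms contribute at most $4\delta^{1/4}+\e^{-ctL}$ to \eqref{eq:int}. This proves \eqref{eq:main}.

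If $\max_iI_i\to0$, we can let $\delta\to0$ with $J=\varnothing$, and noise sensitivity follows. The converse holds because $c_f(t)\ge\e^{-t}p(1-p)I_i^2$ for every $i$, by \eqref{eq:cov}.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec:2}

For arbitrary biases only the first part of Lemma \ref{lem:four} is available. We begin by bounding its right side in terms of boosters. Constants are again universal.

\begin{lemma}\label{lem:boost}
Let $f$ be increasing and Boolean, let $m\ge1$, and let $g:=\sum_{|S|\le m}\hat f(S)\chi_S$. Then
\begin{equation}
 \sum_{S\ne\varnothing}\sigma_S^2\|\nabla_Sg\|^4\le C^m\beta_m(f)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Lambda_S:=\|\nabla_Sg\|^2$. This vanishes if $|S|>m$, and otherwise $\Lambda_S\le\|\nabla_Sf\|^2\le4^m$. By \eqref{eq:grad}, for every $S$,
\begin{equation}\label{eq:up}
 \sum_{T\supseteq S}\sigma_{T\setminus S}^2\Lambda_T\le2^m\Lambda_S\le8^m.
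\end{equation}
Fix $\theta>0$, and call a nonempty set $S$ \emph{heavy} if $\Lambda_S>\theta$. Call bit $i$ \emph{rare} if it takes its less likely value, with the value one chosen in case of a tie. This has probability $r_i\in[\sigma_i^2,2\sigma_i^2]$. Let $Y$ be the number of heavy sets all of whose bits are rare. By \eqref{eq:up} with $S=\varnothing$,
\begin{equation}\label{eq:heavy}
 \sum_{S\ne\varnothing}\sigma_S^2\Lambda_S^2\le8^m\theta+16^m\,\E Y.
\end{equation}

Write $r_S:=\prod_{i\in S}r_i$. By \eqref{eq:up}, the sum of $r_{T\setminus S}$ over all heavy $T\supseteq S$ is at most $16^m/\theta$. Sorting pairs of heavy sets by their intersection, we find that
\begin{equation}
 \E(Y^2)\le\sum_{T'\text{ heavy}}r_{T'}\sum_{S\subseteq T'}\ \sum_{\text{heavy }T\supseteq S}r_{T\setminus S}
 \le\frac{32^m}\theta\,\E Y.
\end{equation}
The Cauchy--Schwarz inequality now gives $\E Y\le32^m\theta^{-1}\P\{Y>0\}$.

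Suppose that $S$ is heavy and that all of its bits are rare. Let $f^1$ and $f^0$ be obtained from $f$ by setting all bits in $S$ to one and to zero, respectively. Since $f$ is increasing, $\nabla_Sf$ vanishes wherever $f^1=f^0$. Thus $\theta<\Lambda_S\le4^m\E(f^1-f^0)$. In other words, the oscillation of the function
\begin{equation}\label{eq:fS}
 f_S-\E f=\sum_{\varnothing\ne T\subseteq S}\hat f(T)\chi_T
\end{equation}
exceeds $4^{-m}\theta$. Some term $\hat f(T)\chi_T$ therefore has supremum norm at least $8^{-m}\theta/2$. That supremum is attained at $\bm X$, because $|\chi_i|$ is largest when bit $i$ is rare. By M\"obius inversion,
\begin{equation}
 \hat f(T)\chi_T=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}(f_{T'}-\E f).
\end{equation}
Hence $|f_{T'}(\bm X)-\E f|\ge16^{-m}\theta/2$ for some $T'\subseteq S$.

Markov's inequality shows that $\P\{Y>0\}\le2\cdot16^m\beta_m(f)/\theta$. So \eqref{eq:heavy} is at most $C^m(\theta+\theta^{-2}\beta_m(f))$. Optimize over $\theta$ to finish.
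\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
By \eqref{eq:fS},
\begin{equation}
 \max_{|S|\le m}|f_S-\E f|\le2^m\Bigl(\sum_{1\le|T|\le m}\hat f(T)^2\chi_T^2\Bigr)^{1/2}.
\end{equation}
Therefore $\beta_m(f)\le2^m(\e^mc_f(1))^{1/2}$, which proves necessity.

For sufficiency, let $\Gamma$ contain each index independently with probability $1/2$, and let $b_i:=(\nabla_if)_\Gamma$. By \eqref{eq:grad} and \eqref{eq:restrict},
\begin{equation}
 \Phi(f):=\sum_i\sigma_i^2\,\E(b_i^2)=\sum_S|S|\,2^{1-|S|}\hat f(S)^2.
\end{equation}
Fix $\eta\in(0,1)$ and $m\ge1$. As in \eqref{eq:small}, Proposition \ref{pr:key} shows that the values $b_i\le\eta$ contribute at most $C/\sqrt{\log(1/\eta)}$ to $\Phi(f)$.

Let $g$ be as in Lemma \ref{lem:boost}, and write $b_i=x_i+y_i$ with $x_i:=(\nabla_ig)_\Gamma$. Then
\begin{equation}
 \sum_i\sigma_i^2\,\E(y_i^2)=\sum_{|S|>m}|S|\,2^{1-|S|}\hat f(S)^2\le(m+1)2^{-m}.
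\end{equation}
By Jensen's inequality, \eqref{eq:four} applied to each $\nabla_ig$, and Lemma \ref{lem:boost},
\begin{equation}
 \sum_i\sigma_i^2\,\E(x_i^4)\le m\,144^m\sum_{S\ne\varnothing}\sigma_S^2\|\nabla_Sg\|^4\le C^m\beta_m(f)^{1/3}.
\end{equation}
Combining these bounds with \eqref{eq:split}, we obtain
\begin{equation}
 \Phi(f)\le\frac C{\sqrt{\log(1/\eta)}}+\frac{4(m+1)}{2^m}+\frac{C^m\beta_m(f)^{1/3}}{\eta^2}.
\end{equation}
Apply this to $f_n$. Let $n\to\infty$, and then let $m\to\infty$ and $\eta\to0$. It follows that $\Phi(f_n)\to0$. Finally, \eqref{eq:cov} gives $c_{f_n}(t)\le2^N\Phi(f_n)+\e^{-tN}$ for every integer $N\ge1$. Hence $c_{f_n}(t)\to0$ for all $t>0$.
\end{proof}

\section{Some applications to crossings}\label{sec:app}

Throughout this section and the next, all biases lie in $[p,1-p]$ for a fixed $p\in(0,1/2]$.

Condition \eqref{eq:BKS} requires quantitative control of the influences. The condition of Theorem \ref{th:1} is soft, and it can follow from symmetry alone.

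\begin{corollary}\label{co:cyl}
Let $G_n$ be finite vertex-transitive graphs with $|G_n|\to\infty$ vertices, and let $m_n\ge1$ be arbitrary integers. Consider bond or site percolation, with any parameter in $[p,1-p]$, on the product of $G_n$ with the path $\{0,\ldots,m_n\}$. Let $f_n$ be the indicator that the two end copies of $G_n$ are connected. Then $c_{f_n}(t_n)\to0$ whenever $t_n\log|G_n|\to\infty$.
\end{corollary}

\begin{proof}
The automorphisms of $G_n$ preserve $f_n$, and every orbit of bits has at least $|G_n|/2$ elements. Influences are constant on orbits, so \eqref{eq:Bessel} gives $\max_iI_i\le C|G_n|^{-1/2}$. Apply Theorem \ref{th:1}.
\end{proof}

The choice $G_n=(\Z/n\Z)^{d-1}$ covers crossings of lattice cylinders in every dimension $d\ge2$ and with every aspect ratio. No knowledge of the critical point, or of the behavior there, is used.

At the opposite extreme, a connection function that is stable under the dynamics is close to a function of boundedly many bits.

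\begin{corollary}
For all $t,\epsilon>0$ there is a number $N=N(p,t,\epsilon)$ with the following property. If $f$ is a connection function and $\P\{f(\bm X(0))\ne f(\bm X(t))\}\le\epsilon$, then $\|f-f_J\|^2\le\epsilon$ for some set $J$ of at most $N$ bits.
\end{corollary}

\begin{proof}
Choose $\delta$ so that the right side of \eqref{eq:main} is at most $\epsilon/2$. The hypothesis says that $\sum_S(1-\e^{-t|S|})\hat f(S)^2\le\epsilon/2$. Add \eqref{eq:Delta} to obtain $\sum_{S\not\subseteq J}\hat f(S)^2\le\epsilon$.
\end{proof}

\begin{remark}
Noise sensitivity passes to events that are built from finitely many connections, whether or not they are monotone. Suppose that $g$ is a Boolean function of connection functions $f^{(1)},\ldots,f^{(m)}$. Then $|\nabla_ig|\le\sum_j\nabla_if^{(j)}$. If $\Gamma$ contains each index independently with probability $u$, then \eqref{eq:restrict} gives
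\begin{equation}
 c_g(t)=\int_0^{\e^{-t}}\sum_i\sigma_i^2\,\E\bigl[(\nabla_ig)_\Gamma^2\bigr]\,\d u\le m\sum_{j=1}^mc_{f^{(j)}}(t).
\end{equation}
Thus the whole pattern of connections among a fixed number of sets is noise sensitive as soon as no bit is influential for any pair of them. \qed
\end{remark}

\section{A sharp hitting criterion}\label{sec:hit}

For a nonempty compact set $F\subset\R_+$, the \emph{Kolmogorov capacity} ${\rm K}_F(\epsilon)$ is the maximal size of a subset of $F$ whose points are at mutual distance at least $\epsilon$. In \cite{KLM}, the quantity ${\rm K}_F(1/k)$ governs the event that all but a fixed number of $k$ bits equal one at some time in $F$. For a general network, the role of $k$ is taken by $\log(1/\delta)$.

\begin{theorem}\label{th:hit}
Let $f$ be a connection function with $\E f>0$, all of whose influences are at most $\delta\le\e^{-3}$. Let $L:=\log(1/\delta)$. Then for every nonrandom, nonempty compact set $F\subset\R_+$,
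\begin{equation}
 \P\{\exists t\in F:\ f(\bm X(t))=1\}\ge1-\frac C{(\E f)^2}
 \left(\frac1{{\rm K}_F(1/L)}+\frac{\log L}{\sqrt L}\right),
\end{equation}
where $C$ depends only on $p$. If $\E f<1$, the same holds with $1-f$ in place of $f$.
\end{theorem}

\begin{proof}
Let $K:={\rm K}_F(1/L)$, and choose $t_1<\cdots<t_K$ in $F$ with gaps at least $1/L$. The variable $Y:=\sum_{j=1}^Kf(\bm X(t_j))$ has mean $K\E f$. By Theorem \ref{th:1},
\begin{equation}
 \Var Y\le C\sum_{i,j=1}^K\left(\e^{-c|i-j|}+\frac{\log L}{\sqrt L}\right)
 \le C\left(K+K^2\frac{\log L}{\sqrt L}\right).
\end{equation}
Chebyshev's inequality gives the required bound on $\P\{Y=0\}$. The function $1-f$ has the same covariances as $f$.
\end{proof}

Suppose that $\delta\to0$ and that $\E f$ stays away from $0$ and $1$. Then, with probability tending to one, both connection and disconnection occur during $F$, provided that
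\begin{equation}\label{eq:crit}
 {\rm K}_F\bigl(1/\log(1/\delta)\bigr)\to\infty.
\end{equation}
Here $F$ may vary with the network. Every fixed infinite $F$ satisfies \eqref{eq:crit}. In particular, the number of switches of $f$ during any fixed time interval tends to infinity in probability. Thus such sequences are volatile in the sense of Jonasson and Steif \cite{JS}.

We end by showing that neither \eqref{eq:crit} nor the time scale in Theorem \ref{th:1} can be improved for general networks. Take fair bits, and join two points by $2^n$ disjoint paths of $n$ bonds each. This is the tribes function of \cite{BL}. We have $\E f\to1-\e^{-1}$, and each influence equals $2^{1-n}(1-2^{-n})^{2^n-1}$. So we may take $L=(n-1)\log2$.

Cover $F$ by $K:={\rm K}_F(1/L)$ intervals of length $2/L$. A given bond is open at some time in one such interval with probability at most $\frac12(1+2/L)$. Hence a given path is open at some time in $F$ with probability at most $CK2^{-n}$. The paths are independent. If $K$ stays bounded, then for large $n$,
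\begin{equation}
 \P\{f(\bm X(t))=0\text{ for all }t\in F\}\ge(1-CK2^{-n})^{2^n},
\end{equation}
which stays away from zero. Finally, a path that is open at time $0$ remains open until time $t$ with probability at least $1-nt$. Therefore $c_f(t)\ge\Var f-nt$, and no memory is lost in the limit when $t=o(1/L)$.

\end{document}
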